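# The slow manifold of the rotating Boussinesq equations: sharp exponential accuracy, non-existence, and logarithmic lifespan

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional inviscid rotating stratified Boussinesq equations at small Rossby number $\varepsilon$. In Sobolev spaces of finite order, we construct a manifold parametrized by the potential vorticity that is invariant up to an error $e^{-c/\varepsilon}$. On the torus this order is optimal: every uniformly Lipschitz manifold through a steady jet has an error of at least $e^{-C/\varepsilon}$. On both the torus and the whole space, no exactly invariant $C^1$ slow manifold passes through certain elementary steady flows. Finally, nearly balanced solutions with arbitrary potential vorticity of order one, including regularized vortex patches, exist for a time $c\log(1/\varepsilon)$. Previous bounds were of order $\log\log(1/\varepsilon)$.

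## 1. Introduction

On $\mathbb R^3$ or $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$, consider
$$
\partial_tU+u\cdot\nabla U+\varepsilon^{-1}AU+(\nabla p,0)=(\nu\Delta u,\nu'\Delta\theta),\qquad \operatorname{div}u=0, \tag{1.1}
$$
where $U=(u,\theta)$, $AU=(-u_2,u_1,\theta/F,-u_3/F)$, and $F>0$ is fixed. These are the "Primitive Equations" of Charve [4]. Unless stated otherwise, $\nu=\nu'=0$.

Put
$$
\Omega U=\partial_1u_2-\partial_2u_1-F\partial_3\theta,\qquad B(U,U')=F\operatorname{curl}u\cdot\nabla\theta'.
$$
By Ertel's theorem, the *potential vorticity*
$$
Q(U)=\Omega U-\varepsilon B(U,U)
$$
is transported by inviscid solutions. For $m\ge2$, $Q$ maps $H^{m+1}$ into $Y^m:=H^m\cap\dot H^{-1}$. On the torus, elements of $\dot H^{-1}$ have mean zero. All Sobolev indices are integers.

A *balance relation* is a map $M$, from an open subset of $Y^m$ to the divergence-free fields in $H^{m+1}$, such that $Q(M(q))=q$. Its graph is a candidate slow manifold. Its *balanced model* is
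$$
\partial_tq+u\cdot\nabla q=0,\qquad (u,\theta)=M(q). \tag{1.2}
$$
The quasi-geostrophic system is (1.2) with $M$ replaced by
$$
K=(-\partial_2,\partial_1,0,-F\partial_3)\Delta_F^{-1},\qquad \Delta_F=\partial_1^2+\partial_2^2+F^2\partial_3^2 .
$$

The basic questions are how accurately, and for how long, the potential vorticity can determine the whole flow. Whether it can do so exactly is the slow manifold problem, which goes back to Lorenz [12, 13].

### Previous results

*Lifespan.* For fixed positive viscosities and small $\varepsilon$, global existence is known for large ill-prepared data [1, 5]. These results degenerate as the viscosity vanishes. The inviscid quasi-geostrophic limit was justified by Bourgeois and Beale [2] for prepared data, and by Dutrifoy [9] for ill-prepared data of vortex patch type.

For regularized patches, Charve obtained a lifespan of order $\log\log(1/\varepsilon)$ when $\nu=\nu'$ [3], and of order $\log\log\log(1/\varepsilon)$ when $\nu\ne\nu'$ [4]. To my knowledge, nothing beyond $\log\log(1/\varepsilon)$ is known for the inviscid system with general potential vorticity of order one, even for prepared data. Longer times are known in a vertical-slice model with small potential vorticity [8].

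*Accuracy.* The expected optimal accuracy of balance is $e^{-c/\varepsilon}$; see Vanneste [20]. Estimates of this kind are classical in finite dimensions [7, 14, 16]. For fluid equations, exponential estimates are due to Wirosoetisno [23] and, for the viscous hydrostatic equations, to Temam and Wirosoetisno [18, 19]. The latter use Fourier truncation, require Gevrey regularity, and give errors $\exp(-c\varepsilon^{-a})$ with $a<1$.

*Obstructions.* Vanneste and Yavneh [21] used exponential asymptotics to compute wave generation by sheared plane waves in an unbounded Couette flow. I know of no previous proof of non-existence, or of an exponential lower bound, in a finite-energy phase space for (1.1).

### New results

**Theorem 1 (exponential accuracy).** Let $F>0$, $m\ge3$ and $R,T\ge1$. There are constants $c,C,\varepsilon_0>0$ and an open convex set $\mathcal B\supset\{\|q\|_{Y^m}\le R\}$ with the following property. For $\varepsilon\le\varepsilon_0$ there is a real-analytic balance relation $M$ on $\mathcal B$ such that
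$$
\|M(q)-Kq\|_{H^{m+1}}\le C\varepsilon,\qquad \|M(q)-M(q')\|_{H^{j+1}}\le C\|q-q'\|_{Y^j}\quad(2\le j\le m). \tag{1.3}
$$
If $\|q_0\|_{Y^m}\le R$, then (1.2) has a solution $q^b$ on $[0,T]$ with datum $q_0$. The solution of (1.1) with datum $M(q_0)$ exists on $[0,T]$, has $Q(U)\in\mathcal B$, and satisfies
$$
\sup_{[0,T]}\Big(\|U-M(Q(U))\|_{H^m}+\|U-M(q^b)\|_{H^m}\Big)\le e^{-c/\varepsilon}.
$$
On $\mathbb T^3$, the graph of $M$ contains the steady jet $(\sin x_2,0,0,0)$.

Write $\|q\|_\flat=\|q\|_2+\|q\|_\infty+\|q\|_{\dot H^{-1}}$.

**Theorem 2 (logarithmic lifespan).** Let $F>0$, $m\ge3$ and $R\ge1$. There are $c,\varepsilon_0>0$ and, for each $\varepsilon\le\varepsilon_0$, a balance relation $M$ with the following property. It is defined at every $q_0$ with
$$
\|q_0\|_\flat\le R,\qquad \|q_0\|_{H^m}\le\exp(\varepsilon^{-1/30}).
$$
For such $q_0$, let $U_0$ be divergence-free and let $\nu,\nu'\ge0$, with
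$$
\|U_0-M(q_0)\|_{H^{m+1}}\le\exp(\varepsilon^{-1/30}),\qquad \|U_0-M(q_0)\|_2+\nu+\nu'\le\exp(-\varepsilon^{-1/20}).
$$
Then (1.1) and (1.2) have solutions $U$ and $q^b$ on $[0,c\log(1/\varepsilon)]$ with data $U_0$ and $q_0$. On this interval,
$$
\|U-M(q^b)\|_{H^m}\le\exp(-c\varepsilon^{-1/20}),\qquad \|M(q^b)-Kq^b\|_{H^1\cap W^{1,\infty}}\le\varepsilon^{1/2}.
$$

For example, $q_0$ may be any function in $L^2\cap L^\infty\cap\dot H^{-1}$ mollified at scale $\varepsilon^\beta$, for any $\beta>0$ and $\varepsilon$ small. This includes the patches of [4], with no regularity of the patch boundary. Unlike [3, 4, 9], Theorem 2 requires prepared data. It uses no dispersion, so it also covers the torus and $F=1$.

Call a steady solution $\bar U\in H^\infty$ a *shear equilibrium* if
$$
\bar U(x)=(x_2,0,0,0)+O(|x|^2)\quad\text{as }x\to0 .
$$
The jet in Theorem 1 is one example.

On $\mathbb R^3$ there are compactly supported examples. Use cylindrical coordinates about the vertical line through $(0,1,0)$. Take $V(r,z)\in C_c^\infty((0,\infty)\times\mathbb R)$, independent of $z$ for small $|z|$ and equal to $1-r$ near $(1,0)$. Set
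$$
\bar u=Ve_\varphi,\qquad \bar p=-\int_r^\infty\Big(\frac{V^2}{s}+\frac V\varepsilon\Big)ds,\qquad \bar\theta=-\varepsilon F\partial_z\bar p .
$$
In both examples the Sobolev norms of $\bar U$ are bounded uniformly for $\varepsilon\le1$.

**Theorem 3 (no exact slow manifold).** Let $0<F\le1$, $0<\varepsilon\le1$ and $m\ge3$. Let $\bar U$ be a shear equilibrium and put $\bar q=Q(\bar U)$.

**(a)** Let $\mu\ge1$. Let $M$ be any balance relation on $\mathcal N=\{\|q-\bar q\|_{Y^m}<1/\mu\}$ satisfying
$$
\|M(q)-M(q')\|_{H^{m+1}}\le\mu\|q-q'\|_{Y^m},\qquad \|M(q)-\bar U\|_2\le\mu\|q-\bar q\|_{Y^{m-1}}. \tag{1.4}
$$
Then some solution starting on the graph of $M$ exists on $[0,1]$, has $Q(U)\in\mathcal N$, and satisfies
$$
\sup_{[0,1]}\|U-M(Q(U))\|_2\ge\mu^{-C}e^{-C/\varepsilon}.
$$
The constant $C$ depends only on $F$, $m$ and a bound for finitely many Sobolev norms of $\bar U$.

**(b)** No $C^1$ balance relation defined near $\bar q$ with $M(\bar q)=\bar U$ has a locally invariant graph.

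On $\mathbb T^3$, for $R$ large, the map of Theorem 1 satisfies (1.4) with $\mu$ independent of $\varepsilon$. So for $F\le1$, the range considered in [4], **the best possible accuracy in this class lies between $e^{-C/\varepsilon}$ and $e^{-c/\varepsilon}$.** We do not determine the optimal constant in the exponent.

### Method

We use the slaving iteration of [22] and Cauchy estimates as in [14, 16]. In Eulerian variables each step appears to lose a derivative. We instead iterate in the Lagrangian flow map. All the operators depend holomorphically on this map in one fixed Sobolev space, which is the mechanism behind the analyticity of particle paths [6, 10, 17]. A weighted norm makes the estimates depend only logarithmically on high Sobolev norms, and this yields Theorem 2.

For Theorem 3, localized wave packets in the spirit of [11] reduce the problem to the ordinary differential equations of [21]. We treat those by a positivity argument, which needs no asymptotic expansion.

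We use the standard Moser product and commutator estimates, and the standard facts on composition with Sobolev diffeomorphisms [10, 15]. We also use local well-posedness of (1.1) in $H^{m+1}$, with the continuation estimate
$$
\|U(t)\|_{H^{m+1}}\le\|U(0)\|_{H^{m+1}}\exp\Big(C\int_0^t\|\nabla U\|_\infty\Big). \tag{1.5}
$$
Since $A$ is skew, $C$ is independent of $\varepsilon,\nu,\nu'$.

## 2. The operators in Lagrangian variables

### Linear algebra

Define $Eg=(-g_2,g_1,0,-Fg_3)$ for $g\in\mathbb R^3$. Then
$$
\Omega=\operatorname{div}E^T,\qquad K=E\nabla\Delta_F^{-1},\qquad AE\nabla\psi=-(\nabla\psi,0).
$$
The operator $K\Omega$ is the orthogonal projector onto the fields $E\nabla\psi$, which are divergence-free.

Let $\mathbb P$ be the Leray projector, acting as the identity on $\theta$ and on constants. Set
$$
W=\mathbb P-K\Omega,\qquad \mathcal T=WA^{-1}W .
$$
Thus $W$ is the orthogonal projector onto the waves. We have
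$$
\Omega K=I,\qquad \Omega W=0,\qquad WAK=0,\qquad WA\mathcal T=W. \tag{2.1}
$$
Only the last identity needs comment. If $w=Ww$, then $\langle A^{-1}w,(\nabla\psi,0)\rangle=\langle w,E\nabla\psi\rangle=0$, so $A^{-1}w$ is divergence-free. Hence $\mathcal Tw=A^{-1}w-K\Omega A^{-1}w$, and $WA\mathcal Tw=w$.

### Norms

For $m\ge2$ and $L\ge1$, set
$$
|f|_L=\|f\|_2+\|f\|_\infty+e^{-L}\|f\|_{H^m},
$$
$$
\|V\|_{X,L}=|V|_L+|\nabla V|_L,\qquad \|q\|_{Y,L}=|q|_L+\|q\|_{\dot H^{-1}}.
$$
Let $X$ and $Y$ be the complexifications of $H^{m+1}$ and $Y^m$ with these norms. In Sections 2 and 3, constants $C$ depend only on $F$ and $m$. We assume $L\ge L_0(F,m)$, with $L_0$ large.

For all $L\ge1$, and for a fixed symbol $\sigma$ that is homogeneous of degree zero and smooth away from $0$,
$$
|fg|_L\le C|f|_L|g|_L,\qquad |\sigma(D)f|_L\le CL|f|_L. \tag{2.2}
$$
The first bound is Moser's inequality. For the second, a dyadic decomposition gives
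$$
\|\sigma(D)f\|_\infty\le C\big(\|f\|_2+k\|f\|_\infty+2^{-k/2}\|f\|_{H^2}\big),
$$
and we take $k=\lceil3L\rceil$.

For a vector field $\zeta$, write $\eta=\mathrm{id}+\zeta$, $J=\det D\eta$ and $G=(D\eta)^{-1}$.

**Lemma 4.** On the complex ball $\|\zeta\|_{X,L}<L^{-2}$ there are holomorphic families of linear maps $K_\zeta:Y\to X$ and $\mathcal T_\zeta:X\to X$, and of bilinear maps $B_\zeta:X\times X\to Y$, with
$$
\|K_\zeta\|\le CL,\qquad \|\mathcal T_\zeta\|\le CL^2,\qquad \|B_\zeta\|\le C .
$$
For real $\zeta$ they are given by
$$
\begin{gathered}
K_\zeta q=\big(K[(q/J)\circ\eta^{-1}]\big)\circ\eta,\qquad \mathcal T_\zeta V=\big(\mathcal T[V\circ\eta^{-1}]\big)\circ\eta,\\
B_\zeta(V,V')=J\,B(V\circ\eta^{-1},V'\circ\eta^{-1})\circ\eta .
\end{gathered} \tag{2.3}
$$

*Proof.* By (2.2), the functions $G-I$ and $J^{\pm1}-1$ are holomorphic in $\zeta$ and have $|\cdot|_L$ norm at most $CL^{-2}$. For real $\zeta$, the map $\eta$ is a diffeomorphism.

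For $S=I$ or $S=E^TE$, let $\Pi_S=\nabla(\operatorname{div}S\nabla)^{-1}\operatorname{div}$. The operator $f\mapsto\Pi_S[(JGSG^T-S)f]$ has norm at most $C/L$ for $|\cdot|_L$. Therefore
$$
I_{S,\zeta}=\big(I+\Pi_S(JGSG^T-S)\big)^{-1}
$$
is holomorphic and has norm at most $2$. Define
$$
\Pi_{S,\zeta}f=G^TI_{S,\zeta}\Pi_S(JGf),\qquad K_\zeta q=EG^TI_{E^TE,\zeta}\nabla\Delta_F^{-1}q .
$$
Then $|\Pi_{S,\zeta}f|_L\le CL|f|_L$ and $|K_\zeta q|_L\le C\|q\|_{Y,L}$.

For real $\zeta$, Piola's identity reads $(\operatorname{div}f)\circ\eta=J^{-1}\operatorname{div}(JG\,f\circ\eta)$. It turns the equation $\operatorname{div}S\nabla\psi=\operatorname{div}(f\circ\eta^{-1})$ into
$$
\operatorname{div}\big(JGSG^T\nabla(\psi\circ\eta)\big)=\operatorname{div}(JGf).
$$
Applying $\nabla(\operatorname{div}S\nabla)^{-1}$ shows that $\Pi_{S,\zeta}f=(\Pi_S[f\circ\eta^{-1}])\circ\eta$. The same computation gives (2.3) for $K_\zeta$.

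Put $\partial_j^\eta=(G^T\nabla)_j$. Since Fourier multipliers commute with derivatives,
$$
\partial^\eta_j\Pi_{S,\zeta}f=\Pi_{S,\zeta}\partial_j^\eta f,\qquad \partial_j^\eta K_\zeta q=E\,\Pi_{E^TE,\zeta}(qe_j/J)
$$
for real $\zeta$. Both sides are holomorphic with values in $H^{m-1}$, so these identities hold for complex $\zeta$ too. As $\nabla=D\eta^T\nabla^\eta$, the maps $\Pi_{S,\zeta}:X\to X$ and $K_\zeta:Y\to X$ are holomorphic, with norms at most $CL$.

We have $WU=U-(\Pi_Iu,0)-E\Pi_{E^TE}E^TU$. Define $\mathcal T_\zeta$ by replacing each $\Pi_S$ in $WA^{-1}W$ with $\Pi_{S,\zeta}$.

Finally, pulling back the 3-form $\sum_jdu_j\wedge dx_j\wedge d\theta'$ gives
$$
B_\zeta(V,V')=F\sum_{j=1}^3(\nabla V_j\times\nabla\eta_j)\cdot\nabla V_4'
=F\operatorname{div}\Big(V_4'\sum_{j=1}^3\nabla V_j\times\nabla\eta_j\Big).
$$
This is affine in $\zeta$. The first expression bounds its $|\cdot|_L$ norm, and the second bounds its $\dot H^{-1}$ norm. ∎

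## 3. Construction of the balance relation

Fix an integer $n\ge1$ with
$$
\varepsilon nL^{11}\le1. \tag{3.1}
$$
For $0\le j\le n+1$, consider the complex domains
$$
\mathcal O_j=\Big\{(\zeta,q):\ \|\zeta\|_{X,L}<L^{-2}\Big(1-\frac j{2(n+1)}\Big),\ \|q\|_{Y,L}<L\Big\}.
$$
Starting from $V_0=0$, define four-component fields $V_{j+1}(\zeta,q)$ by
$$
V_{j+1}=K_\zeta\big(q+\varepsilon B_\zeta(V_{j+1},V_{j+1})\big)-\varepsilon\mathcal T_\zeta\dot V_j,\qquad \dot V_j:=\partial_\zeta V_j[v_j]. \tag{3.2}
$$
Here $j$ indexes the iterates, and $v_j$ is the velocity part of $V_j$.

**Proposition 5.** For $0\le j\le n$ and $(\zeta,q)\in\mathcal O_{j+1}$, equation (3.2) has a unique solution in the ball $\|V\|_{X,L}\le2L^3$. This solution is holomorphic, real at real points, and bounded by $L^3$. Moreover,
$$
\sup_{\mathcal O_{n+1}}\|V_{n+1}-V_n\|_{X,L}\le(C/L)^n. \tag{3.3}
$$
The map $M(q):=V_n(0,q)$ is a balance relation on the real ball $\|q\|_{Y,L}<L$, and
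$$
\|M(q)-Kq\|_{X,L}\le\varepsilon L^{11}\le1. \tag{3.4}
$$

*Proof.* All unmarked norms are in $X$. If $H$ is bounded and holomorphic on $\mathcal O_j$, Cauchy's estimate gives
$$
\|\partial_\zeta H[v]\|\le4nL^2\|v\|\sup_{\mathcal O_j}\|H\|\quad\text{on }\mathcal O_{j+1}. \tag{3.5}
$$
Assume inductively that $\|V_j\|\le L^3$. Then $\|\varepsilon\mathcal T_\zeta\dot V_j\|\le C\varepsilon nL^{10}\le C/L$ on $\mathcal O_{j+1}$. Also $\|K_\zeta q\|\le CL^2$.

On the ball of radius $2L^3$, the quadratic term in (3.2) has size at most $C\varepsilon L^7$ and Lipschitz constant at most $C\varepsilon L^4\le1/2$. So the right side of (3.2) is a contraction of this ball into the ball of radius $L^3$. Its fixed point is a uniform limit of holomorphic Picard iterates, which are real at real points.

Let $d_j=\sup_{\mathcal O_j}\|V_j-V_{j-1}\|$. Apply (3.5) to
$$
\dot V_j-\dot V_{j-1}=\partial_\zeta(V_j-V_{j-1})[v_j]+\partial_\zeta V_{j-1}[v_j-v_{j-1}].
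$$
This gives $d_{j+1}\le C\varepsilon nL^7d_j\le CL^{-4}d_j$. Since $d_1\le L^3$, (3.3) follows.

At $\zeta=0$ we may use Cauchy's estimate with radius $L^{-2}/2$. This gives $\|\dot V_{n-1}(0,q)\|\le2L^8$, and hence (3.4). By (2.1) and (3.2), $M(q)$ is divergence-free and $\Omega M=q+\varepsilon B(M,M)$. That is, $Q(M(q))=q$. ∎

We record two consequences of uniqueness.

**Consistency.** Fix $\varepsilon$ and $n$. Increasing $L$, subject to (3.1), or decreasing $m$ enlarges the uniqueness ball. By induction on $j$, the corresponding maps $V_j$ agree on their common open domain. In particular the corresponding maps $M$ agree.

**Relabelling.** From now on we write the first argument of $V_j$ as $\eta$ instead of $\zeta$. Let $\phi$ be a volume-preserving diffeomorphism, so close to the identity in $H^{m+1}$ that composition with $\phi$ has norm at most $2$ on $X$. If $(\eta,q)$ and $(\eta\circ\phi,q\circ\phi)$ are real points of $\mathcal O_j$, then
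$$
V_j(\eta\circ\phi,q\circ\phi)=V_j(\eta,q)\circ\phi,\qquad \dot V_j(\eta\circ\phi,q\circ\phi)=\dot V_j(\eta,q)\circ\phi. \tag{3.6}
$$
Indeed, the second identity follows from the first by differentiating along $\eta+sv_j(\eta,q)$. By (2.3), $V_{j+1}(\eta,q)\circ\phi$ then solves (3.2) at the relabelled point. It lies in the uniqueness ball, so the first identity holds for $j+1$.

**Proposition 6.** If $q_0$ is real and $\|q_0\|_{Y,L}\le L/4$, then (1.2) has a solution $q\in C([0,t_*];Y^m)$, where $t_*=t_*(L)>0$. The field $U^b=M(q)$ satisfies
$$
\partial_tU^b+u^b\cdot\nabla U^b+\varepsilon^{-1}AU^b+(\nabla p^b,0)=\mathcal R,\qquad \|\mathcal R\|_2\le\varepsilon^{-1}e^{-n}. \tag{3.7}
$$

*Proof.* Solve the Banach space ODE $\partial_t\eta=v_n(\eta,q_0)$ with $\eta(0)=\mathrm{id}$. Its speed is at most $L^3$. By (2.3) and (3.2), $v_n\circ\eta^{-1}$ is divergence-free, so $\eta$ preserves volume.

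Put $q=q_0\circ\eta^{-1}$. The transport equation gives $\|q-q_0\|_{\dot H^{-1}}\le tL^3\|q_0\|_\infty$. For $t\le t_*(L)$, composition with $\eta^{\pm1}$ has norm at most $2$ for $|\cdot|_L$ and on $X$, and $\|q\|_{Y,L}<L$.

Apply (3.6) at $(\mathrm{id},q(t))$ with $\phi=\eta(t)$. It gives $V_n(\eta,q_0)=M(q)\circ\eta$, so $q$ solves (1.2). Differentiating in time and using (3.6) again, we get
$$
D_tU^b=\dot V_n(\mathrm{id},q),\qquad D_t=\partial_t+u^b\cdot\nabla .
$$

Set $\mathcal R=\mathbb P(D_tU^b+\varepsilon^{-1}AU^b)$. By (2.1) and (3.2), $WAV_{n+1}=-\varepsilon W\dot V_n$ at $\eta=\mathrm{id}$. Hence
$$
W\mathcal R=\varepsilon^{-1}WA(V_n-V_{n+1})(\mathrm{id},q). \tag{3.8}
$$

Ertel's identity with forcing $\mathcal R$ reads
$$
D_tQ(U^b)=\Omega\mathcal R-\varepsilon B(\mathcal R,U^b)-\varepsilon B(U^b,\mathcal R).
$$
Its left side is $D_tq=0$. Since $B(U,U')=F\operatorname{div}(\theta'\operatorname{curl}u)=F\operatorname{div}(u\times\nabla\theta')$, we obtain
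$$
\|K\Omega\mathcal R\|_2\le C\varepsilon\|\nabla U^b\|_\infty\|\mathcal R\|_2\le\tfrac12\|\mathcal R\|_2 .
$$
Thus $\|\mathcal R\|_2\le2\|W\mathcal R\|_2$. Now (3.3) and (3.8) give (3.7), since $L_0$ is large. ∎

## 4. Proofs of Theorems 1 and 2

**Proposition 7.** Let $m\ge3$ and $R\ge1$. There is $C_*=C_*(F,m,R)$ with the following property. Let $h\ge1$, $T\ge0$ and $\Lambda=C_*he^{C_*T}$. Assume (3.1) and $L\ge\Lambda$. Let $U_0$ be divergence-free, and suppose
$$
\|q_0\|_\flat\le R,\qquad \|q_0\|_{H^m}\le e^h,\qquad \|U_0-M(q_0)\|_{H^{m+1}}\le e^h,
$$
$$
\|U_0-M(q_0)\|_2+\nu+\nu'+\varepsilon^{-1}e^{-n}\le\delta\le e^{-\Lambda}.
$$
Then $q^b$ and $U$ exist on $[0,T]$. Both $q^b$ and $Q(U)$ have $\|\cdot\|_{Y,L}$ norm at most $L/4$, and
$$
\|U-M(q^b)\|_{H^m}+\|Q(U)-q^b\|_{Y^{m-1}}\le\delta^{1/(m+2)}. \tag{4.1}
$$

*Proof.* Constants may now depend on $R$, but not on $L$ or $C_*$.

*Step 1: the balanced solution.* By Proposition 6, $q=q^b$ can be continued as long as $\|q\|_{Y,L}\le L/4$. Work on such an interval inside $[0,T]$.

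Transport preserves $\|q\|_2$ and $\|q\|_\infty$. The energy estimate for (3.7) gives $\|U^b(t)\|_2\le\|U^b(0)\|_2+T\delta$, and $T\delta\le1$. Using (3.4) and $\|Kq\|_2\simeq\|q\|_{\dot H^{-1}}$, we get $\|q\|_\flat\le R_1$ for a constant $R_1=R_1(F,R)$.

Put $y(t)=\log(e+\|q(t)\|_{H^m})$ and
$$
L(t)=\min\{L,\ L_0+4(R_1+1)+y(t)\}.
$$
Whichever term attains the minimum, $\|q(t)\|_{Y,L(t)}\le L(t)/4$. By consistency, (3.4) holds at time $t$ with $L(t)$ in place of $L$. Combining this with (2.2), applied to $\nabla K$ with parameter $y(t)$, gives
$$
\|\nabla U^b\|_\infty\le Cy,\qquad \|U^b\|_{H^{m+1}}\le Ce^{y}. \tag{4.2}
$$

The commutator estimate for the transport equation is
$$
\frac d{dt}\|q\|_{H^m}\le C\big(\|\nabla u^b\|_\infty\|q\|_{H^m}+\|q\|_\infty\|u^b\|_{H^{m+1}}\big).
$$
By (4.2), $y'\le Cy$, so $y(t)\le2he^{Ct}$. For $C_*$ large this gives $y\le L$, and hence $\|q\|_{Y,L}\le R_1+1<L/4$. So $q$ exists on $[0,T]$.

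*Step 2: the true solution.* Let $\Lambda'$ denote quantities of the form $Che^{CT}$, where $C$ may grow from line to line. Put $Z=U-U^b$, and work on an interval where $\|\nabla Z\|_\infty\le1$.

By (1.5) and (4.2), the $H^{m+1}$ norms of $U$ and $U^b$ are at most $e^{\Lambda'}$. Subtracting (3.7) from (1.1) gives
$$
\frac d{dt}\|Z\|_2\le\|\nabla U^b\|_\infty\|Z\|_2+\|\mathcal R\|_2+(\nu+\nu')\|\Delta U^b\|_2 .
$$
Thus $\|Z\|_2\le e^{\Lambda'}\delta$. By interpolation and the formula for $Q$,
$$
\|Z\|_{H^m}+\|Q(U)-q^b\|_{Y^{m-1}}\le e^{\Lambda'}\delta^{1/(m+1)}.
$$
The same bound holds at $t=0$ directly from the hypotheses.

Choose $C_*$ so that $\Lambda\ge(m+1)(m+2)\Lambda'$. Then (4.1) holds, and $\|\nabla Z\|_\infty\le Ce^{-\Lambda/(m+2)}\le1/2$. By continuity and (1.5), $U$ exists on $[0,T]$.

Finally, $\|Q(U)\|_\flat\le C$ by (4.1), and $\|Q(U)\|_{H^m}\le e^{\Lambda'}\le e^L$. Hence $\|Q(U)\|_{Y,L}\le L/4$ for $C_*$ large. ∎

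**Proof of Theorem 1.** Fix the parameters $R$ and $h$ of Proposition 7 large enough to cover the given ball in $Y^m$. Fix a large $L\ge\Lambda$, independent of $\varepsilon$. Take
$$
n=\lfloor\varepsilon^{-1}L^{-11}\rfloor,\qquad \delta=\varepsilon^{-1}e^{-n},\qquad \mathcal B=\{q\text{ real}:\|q\|_{Y,L}<L/2\}.
$$
The first bound in (1.3) is (3.4). For the second, apply Cauchy's estimate in $q$ to the construction with $j$ in place of $m$, and use consistency. The error estimate follows from (4.1) and from (1.3) with $j=m-1$.

It remains to treat the jet $\bar U=(\sin x_2,0,0,0)$. Here $\bar q=-\cos x_2$, $K\bar q=\bar U$ and $B(\bar U,\bar U)=0$. So $\dot V_j(\mathrm{id},\bar q)=0$ implies $V_{j+1}(\mathrm{id},\bar q)=\bar U$.

The volume-preserving maps $\phi_s=\mathrm{id}+s\bar u$ leave $\bar q$ and $\bar U$ unchanged. By (3.6), $V_{j+1}(\phi_s,\bar q)=\bar U$ for small $s$. Hence $\dot V_{j+1}(\mathrm{id},\bar q)=0$. Since $\dot V_0=0$, induction gives $M(\bar q)=\bar U$. ∎

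**Proof of Theorem 2.** Take
$$
L=\varepsilon^{-1/22},\qquad n=\lfloor\varepsilon^{-1/2}\rfloor,\qquad h=\varepsilon^{-1/30},\qquad \delta=2\exp(-\varepsilon^{-1/20}),
$$
and $T=c\log(1/\varepsilon)$ with $C_*c<\frac1{22}-\frac1{30}$. For small $\varepsilon$, all the hypotheses of Proposition 7 hold. The conclusions follow from (4.1) and (3.4), after decreasing $c$ if necessary. ∎

## 5. A sheared vorticity anomaly must emit waves

Let $N=1/F\ge1$, $0<\varepsilon\le1$ and $\kappa=1-\varepsilon$. Linearize (1.1) at $(x_2,0,0,0)$ and consider a plane wave with wave vector $\xi(t)=(1,-t,1)$. Its amplitude solves the following system with $f=0$:
$$
\begin{aligned}
\varepsilon a_1'-\kappa a_2+i\varpi&=f_1, &\qquad \varepsilon a_2'+a_1-it\varpi&=f_2,\\
\varepsilon a_3'+Na_4+i\varpi&=f_3, & \varepsilon a_4'-Na_3&=f_4,\\
i(a_1-ta_2+a_3)&=f_5 .
\end{aligned} \tag{5.1}
$$
Its linearized potential vorticity is proportional to $\gamma=a_2+ta_1-F\kappa a_4$. A direct computation gives
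$$
\varepsilon\gamma'=f_2+tf_1-F\kappa f_4+i\kappa f_5. \tag{5.2}
$$

The next lemma says, quantitatively, that a solution with $\gamma\neq0$ cannot decay in both time directions.

**Lemma 8.** Let $a\in C_c^1(\mathbb R;\mathbb C^4)$ and $\varpi\in C_c(\mathbb R)$ satisfy (5.1). Put $\delta=\|\langle t\rangle f\|_2$. Then
$$
|\gamma(0)|^2\le e^{C/\varepsilon}\,\delta\,(\delta+\|a\|_2),\qquad C=C(F).
$$

*Proof.* In this proof, $O(\delta)$ denotes a quantity bounded by $e^{C/\varepsilon}\delta$. Let $\hat g(y)=\int g(t)e^{-ity/\varepsilon}dt$, and write $\hat a=(u,v,w,\theta)$ and $\hat\varpi=p$. These functions are smooth, bounded and square integrable. They satisfy
$$
\begin{gathered}
iyu-\kappa v+ip=\hat f_1,\qquad iyv+u+\varepsilon p'=\hat f_2,\qquad iyw+N\theta+ip=\hat f_3,\\
iy\theta-Nw=\hat f_4,\qquad iu+\varepsilon v'+iw=\hat f_5 .
\end{gathered} \tag{5.3}
$$
The functions $\hat f_j$ are $O(\delta)$ in $H^1(\mathbb R)$, hence in $L^\infty$. By the definition of $\gamma$ and by (5.2),
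$$
\hat\gamma=v+i\varepsilon u'-F\kappa\theta,\qquad \|y\hat\gamma\|_2=O(\delta). \tag{5.4}
$$
The third and fourth equations of (5.3) give
$$
(N^2-y^2)w=yp+iy\hat f_3-N\hat f_4,\qquad (N^2-y^2)\theta=-iNp+N\hat f_3+iy\hat f_4. \tag{5.5}
$$

*Step 1: positivity for $y>N$.* For $y\ge1/2$, put
$$
h=\frac v{iy},\qquad P=p+i\hat f_3-\frac{N\hat f_4}y .
$$
By (5.5), $(N^2-y^2)w=yP$. In particular $P(N)=0$.

The first equation of (5.3) gives $u=\kappa h-p/y+\hat f_1/(iy)$. Substitute this in the fifth and second equations, and use $\kappa+\varepsilon=1$. The result is
$$
\begin{aligned}
\varepsilon h'&=-\frac hy+\Big(\frac1{y^2}+\frac1{y^2-N^2}\Big)P+\frac{g_1}y,\\
\varepsilon P'&=\frac Py+(y^2-\kappa)h+g_2,
\end{aligned} \tag{5.6}
$$
where $g_1$ and $g_2$ are $O(\delta)$ in $L^2(1/2,\infty)$. Consequently
$$
\varepsilon\operatorname{Re}(P\bar h)'=(y^2-\kappa)|h|^2+\Big(\frac1{y^2}+\frac1{y^2-N^2}\Big)|P|^2+\operatorname{Re}\Big(g_2\bar h+\frac{P\bar g_1}y\Big).
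$$

Integrate over $(N,\infty)$. The boundary terms vanish, because $P(N)=0$, $P$ is bounded and $h\to0$. Since $N\ge1$, we have $y^2-\kappa\ge\varepsilon$ on this interval. The Cauchy–Schwarz inequality yields
$$
\|h\|_{L^2(N,\infty)}=O(\delta). \tag{5.7}
$$

*Step 2: crossing $y=N$.* For $0<r\le N-1/2$, let
$$
H(r)=\sup_{0<|y-N|\le r}\Big(|h(y)|+\frac{|P(y)|}{|y-N|^{1/2}}\Big).
$$
Integrate (5.6) from $N$, using $P(N)=0$. For $|y-N|=r$ we obtain
$$
|h(y)-h(N)|+r^{-1/2}|P(y)|\le\frac C\varepsilon\int_0^rs^{-1/2}H(s)\,ds+O(\delta). \tag{5.8}
$$
Gronwall's inequality gives $H(r)\le(|h(N)|+O(\delta))e^{C\sqrt r/\varepsilon}$.

Insert this in (5.8) for $r\le c\varepsilon^2$, with $c$ small. We find $|h(y)-h(N)|\le\frac12|h(N)|+O(\delta)$ on that range. Together with (5.7), this gives $h(N)=O(\delta)$. Hence $H(N-1/2)=O(\delta)$, and $u$ and $v$ are $O(\delta)$ at $y=1/2$.

The derivation of (5.6) also applies for $y\le-1/2$, and its form is preserved by $(h(y),P(y))\mapsto(-h(-y),P(-y))$. So $u$ and $v$ are also $O(\delta)$ at $y=-1/2$.

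*Step 3: approaching $y=0$.* On $|y|\le1/2$ we have $N^2-y^2\ge3/4$. The first equation of (5.3), together with (5.5), gives $|p|+|w|+|\theta|\le C(|u|+|v|+|\hat f|)$. By (5.4) and the fifth equation of (5.3),
$$
\varepsilon(|u'|+|v'|)\le C\big(|u|+|v|+|\hat f|+|\hat\gamma|\big).
$$
For $0<r\le1/2$, (5.4) gives $\int_{|y|>r}|\hat\gamma|=O(\delta)r^{-1/2}$. Gronwall's inequality, started at $\pm1/2$, then gives $u(\pm r)=O(\delta)r^{-1/2}$.

Now $2\pi\varepsilon\gamma(0)=\int\hat\gamma\,dy$. On $[-r,r]$ we integrate the formula for $\hat\gamma$ in (5.4). This gives
$$
|\gamma(0)|\le e^{C/\varepsilon}\big(\delta r^{-1/2}+r^{1/2}\|a\|_2\big).
$$
Take $r=\delta/(2\delta+2\|a\|_2)$, or let $r\to0$ if $\delta=0$. ∎

## 6. Proof of Theorem 3

We follow a small packet of potential vorticity for an exponentially long time, restarting the solution on the graph of $M$ after every half unit of time. If the graph were too nearly invariant, the resulting amplitudes would contradict Lemma 8. Restarting avoids any need for long-time stability of $\bar U$.

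Assume (1.4). We use parameters $T\ge2$ and $\lambda$, and times $|t|\le T+2$. Constants $C$ have the dependence stated in the theorem. In this section, $\lesssim$ and $O(\cdot)$ allow a factor $(\mu T/\varepsilon)^C$. We require $\lambda$ to exceed a sufficiently large power of $\mu T/\varepsilon$. Put
$$
\ell=\lambda^{-2/3},\qquad \beta=\lambda^{-2},\qquad \alpha=\beta\lambda^{-m-1},\qquad \sigma=\frac1{m+1}<\frac13 .
$$

### Step 1: packets

Let $\Sigma_tx=(x_1-tx_2,x_2,x_3)$. For smooth $b$ supported in the unit ball, set
$$
\Phi_b(t,x)=\ell^{-3/2}\,b(\Sigma_tx/\ell)\,e^{i\lambda\xi(t)\cdot x}.
$$
This function is supported in $|x|\le(T+3)\ell<1$, so it makes sense on either domain. For some $k=k(m)$,
$$
\|\Phi_b(t)\|_{H^j}\le C\|b\|_{C^k}(\lambda\langle t\rangle)^j,\qquad |j|\le m+1. \tag{6.1}
$$

To see this, note that $\Phi_b(t)=\Phi_b(0)\circ\Sigma_t$. The map $\Sigma_t^T$ sends the frequency ball of radius $\lambda/2$ about $\lambda\xi(0)$ to frequencies of size comparable to $\lambda\langle t\rangle$. Outside that ball, the decay of $\hat b$ gains any prescribed power of $(\lambda\ell)^{-1}=\lambda^{-1/3}$, if $k$ is large. Since $\langle t\rangle\le\lambda$, this proves (6.1) on $\mathbb R^3$. Sobolev norms on the two domains are equivalent for functions supported in the unit ball.

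Fix a real $b$ with $\|b\|_2=1$, and write $\Phi=\Phi_b$. Call a function a *remainder* if it equals $\lambda^{-1/3}\Phi_{b'}$ with $\|b'\|_{C^k}\lesssim1$, where $b'$ may depend on $t$. The components of
$$
\lambda^{-1}\nabla\Phi-i\xi\Phi,\qquad (\partial_t+\bar u\cdot\nabla)\Phi,\qquad (\nabla\bar U-\nabla\bar U(0))\Phi \tag{6.2}
$$
are remainders. This follows from $(\partial_t+x_2\partial_1)\Phi=0$, Taylor's formula for $\bar U$, and $(\lambda\ell)^{-1}=\lambda\ell^2=\lambda^{-1/3}$. The same holds with $\lambda^{-1}\partial_1\Phi$ in place of $\Phi$.

Define $g(t)=\alpha\,\partial_1\operatorname{Im}\Phi(t)$. By (6.1),
$$
\|g(t)\|_{Y^j}\le C\beta\lambda^{j-m}\langle t\rangle^j,\qquad 0\le j\le m+1. \tag{6.3}
$$
In particular $\bar q+g(t)\in\mathcal N$.

### Step 2: solutions on unit intervals

For $s\in\frac12\mathbb Z$ with $|s|\le T+1$, let $U_s$ solve (1.1) with $U_s(s)=M(\bar q+g(s))$. Write $Z=U_s-\bar U$, with velocity part $z$. Then
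$$
(\partial_t+\bar u\cdot\nabla)Z+z\cdot\nabla\bar U+z\cdot\nabla Z+\varepsilon^{-1}AZ+(\nabla p,0)=0. \tag{6.4}
$$
The energy estimates for (6.4) are uniform in $\varepsilon$. By (1.4) and (6.3), the solution exists on $[s,s+1]$ and satisfies
$$
\|Z\|_{H^{m+1}}\le C\mu\beta\langle t\rangle^m,\qquad \|Z\|_2\lesssim\beta/\lambda,\qquad \|Z\|_{H^m}\lesssim\beta\lambda^{-\sigma}. \tag{6.5}
$$
The last bound follows from the first two by interpolation.

Projecting (6.4) onto gradients gives $\|\nabla p\|_2\lesssim\beta$. Taking its divergence expresses $\Delta p$ through first derivatives of $Z$. Hence $\|\nabla p\|_{H^{m+1}}\lesssim\beta$.

Let $\varrho=Q(U_s)-\bar q-g$. Then $\varrho(s)=0$. Since $\bar u\cdot\nabla\bar q=0$,
$$
(\partial_t+u_s\cdot\nabla)\varrho=-(\partial_t+\bar u\cdot\nabla)g-z\cdot\nabla g-z\cdot\nabla\bar q. \tag{6.6}
$$
In $H^m$, the three source terms are respectively $O(\beta\lambda^{-1/3})$, $O(\beta^2\lambda)$ and $O(\beta\lambda^{-\sigma})$. The same bounds hold in $\dot H^{-1}$, because up to sign they are the divergences of $(\bar u-x_2e_1)g$, $zg$ and $z\bar q$. The transport estimate gives
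$$
\|\varrho\|_{Y^m}\lesssim\beta\lambda^{-\sigma}. \tag{6.7}
$$
In particular $Q(U_s)\in\mathcal N$. We must bound from below
$$
d=\max_s\ \sup_{[s,s+1]}\|U_s-M(Q(U_s))\|_2 .
$$

### Step 3: amplitudes

Write $[G]=\alpha^{-1}\int G\,\overline{\Phi(t)}\,dx$, and put
$$
a^s(t)=[U_s(t)-\bar U],\qquad a^*(t)=[M(\bar q+g(t))-\bar U].
$$
Use (6.1) with $j=-m-1$ and $j=0$, together with (6.5), (1.4) and (6.7). This gives
$$
|a^s(t)|\le\frac{C\mu}{\langle t\rangle},\qquad |a^s(t)-a^*(t)|\lesssim\lambda^{-\sigma}+\frac d\alpha. \tag{6.8}
$$
The constant in the first bound does not depend on $T$.

Suppose $\|G\|_{H^{m+1}}\lesssim\beta$. Then the pairing of $\alpha^{-1}G$ with a remainder is $O(\lambda^{-1/3})$. So (6.2) gives
$$
\lambda^{-1}[\partial_jG]=i\xi_j[G]+O(\lambda^{-1/3}). \tag{6.9}
$$
Applied to the identity $\partial_1(\partial_jp)=\partial_j(\partial_1p)$, this shows that $[\nabla p]=\xi[\partial_1p]+O(\lambda^{-1/3})$. Also
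$$
|[z\cdot\nabla Z]|\lesssim\alpha^{-1}\beta^2\lambda^{-m}=\lambda^{-1}.
$$
Define $\varpi^s$ by $i\varpi^s=\varepsilon[\partial_1p]$. Test (6.4) and $\operatorname{div}z=0$ against $\Phi$, and use (6.2) and (6.9). We find that $(a^s,\varpi^s)$ solves (5.1) on $[s,s+1]$ with $f=O(\lambda^{-1/3})$.

Next apply $\lambda^{-1}[\,\cdot\,]$ to the identity
$$
g+\varrho=\Omega Z-\varepsilon B(\bar U,Z)-\varepsilon B(Z,\bar U)-\varepsilon B(Z,Z).
$$
Since $\operatorname{curl}\bar u(0)=-e_3$ and $\nabla\bar\theta(0)=0$, the right side gives $i\gamma^s+O(\lambda^{-1/3})$, where $\gamma^s=a^s_2+ta^s_1-F\kappa a^s_4$.

By (6.7), the left side gives $\int(\operatorname{Re}\Phi)\overline\Phi+O(\lambda^{-\sigma})$. Integration by parts shows that $\int\overline\Phi{}^{\,2}=O(\lambda^{-1/3})$. Hence
$$
i\gamma^s=\tfrac12+O(\lambda^{-\sigma}). \tag{6.10}
$$

### Step 4: gluing and proof of (a)

Choose $0\le\chi\in C_c^\infty(0,1)$ with $\sum_{s\in\frac12\mathbb Z}\chi(t-s)=1$. Choose $\chi_0\in C_c^\infty(-1,1)$ with $\chi_0(0)=1$. Set
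$$
(a,\varpi)(t)=\chi_0(t/T)\sum_s\chi(t-s)\,(a^s,\varpi^s)(t).
$$
By (6.8) and (6.10), $\|a\|_2\le C\mu$ and $|\gamma(0)|\ge1/4$.

The cutoffs add two terms to the forcing in (5.1). The derivative of $\chi_0(t/T)$ contributes at most $C\mu/(T\langle t\rangle)$, on $|t|\le T$. The derivatives of $\chi$ contribute a bounded multiple of
$$
\sum_s\chi'(t-s)a^s=\sum_s\chi'(t-s)(a^s-a^*),
$$
which is controlled by (6.8). Therefore
$$
\delta:=\|\langle t\rangle f\|_2\le C\mu T^{-1/2}+(\mu T/\varepsilon)^C\Big(\lambda^{-\sigma}+\frac d\alpha\Big). \tag{6.11}
$$

Put $\Theta=\mu e^{1/\varepsilon}\ge e$. Lemma 8 gives $\delta\ge\Theta^{-C_0}$, with $C_0$ independent of $T$ and $\lambda$.

Choose $T=\Theta^{C_1}$ so that the first term in (6.11) is at most $\frac13\Theta^{-C_0}$. Then choose $\lambda=\Theta^{C_2}$, large enough for the preceding steps and so that the term containing $\lambda^{-\sigma}$ is also at most $\frac13\Theta^{-C_0}$. Since $\alpha=\lambda^{-m-3}$, it follows that $d\ge\Theta^{-C}$. A time translate of one of the solutions $U_s$ proves (a).

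### Step 5: proof of (b)

Suppose $M$ is $C^1$, $M(\bar q)=\bar U$, and the graph of $M$ is locally invariant. The first condition in (1.4) holds on $\mathcal N$ for some large $\mu$. By continuity, a solution starting on the graph stays on it as long as its potential vorticity stays in $\mathcal N$. Fix $T$ as in Step 4, and let $\lambda\to\infty$.

Apart from giving $M(\bar q)=\bar U$, the second condition in (1.4) was needed only to estimate $z\cdot\nabla\bar q$ in (6.6). We replace that estimate by a compactness argument.

By (6.3), $g(s)/\beta\rightharpoonup0$ in $Y^m$. Differentiability of $M$ at $\bar q$ then gives $Z(s)/\beta\rightharpoonup0$ in $H^{m+1}$. In $L^2$, the field $Z(t)/\beta$ differs by $O(\beta)$ from the solution of the linearized equation with the same datum. It is also bounded in $H^{m+1}$. Hence $Z(t)/\beta\rightharpoonup0$ in $H^{m+1}$ for each $t\in[s,s+1]$.

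On divergence-free fields, the map $z\mapsto z\cdot\nabla\bar q=\operatorname{div}(z\bar q)$ is compact from $H^{m+1}$ to $Y^m$, because $\bar q\in H^\infty$. By dominated convergence in time, (6.7) is replaced by $\|\varrho\|_{Y^m}=o(\beta)$, for each of the finitely many $s$.

Thus $Q(U_s)$ stays in $\mathcal N$, and $d=0$. Steps 3 and 4 hold with $o(1)$ in place of $\lambda^{-\sigma}$. They give
$$
\Theta^{-C_0}\le\delta\le\tfrac13\Theta^{-C_0}+o(1),
$$
which is a contradiction. ∎

## References

1. A. Babin, A. Mahalov, B. Nicolaenko, *Fast singular oscillating limits and global regularity for the 3D primitive equations of geophysics*, M2AN 34 (2000).
2. A. Bourgeois, J. T. Beale, *Validity of the quasigeostrophic model for large-scale flow in the atmosphere and ocean*, SIAM J. Math. Anal. 25 (1994).
3. F. Charve, *Asymptotics and vortex patches for the quasigeostrophic approximation*, J. Math. Pures Appl. 85 (2006).
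4. F. Charve, *Asymptotics and lower bound for the lifespan of solutions to the Primitive Equations*, arXiv:1411.6859.
5. F. Charve, *Sharper dispersive estimates and asymptotics for a Boussinesq-type system with larger ill-prepared initial data*, Asymptot. Anal. 131 (2023).
6. P. Constantin, V. Vicol, J. Wu, *Analyticity of Lagrangian trajectories for well posed inviscid incompressible fluid models*, arXiv:1403.5749.
7. C. Cotter, S. Reich, *Semi-geostrophic particle motion and exponentially accurate normal forms*, arXiv:math/0510461.
8. A. Del Zotto, L. Melzi, H. Xiang, *Extended stability timescales for the 2D3C rotating stratified Boussinesq equations*, arXiv:2610.37013.
9. A. Dutrifoy, *Slow convergence to vortex patches in quasigeostrophic balance*, Arch. Ration. Mech. Anal. 171 (2004).
10. D. Ebin, J. Marsden, *Groups of diffeomorphisms and the motion of an incompressible fluid*, Ann. of Math. 92 (1970).
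11. A. Lifschitz, E. Hameiri, *Local stability conditions in fluid dynamics*, Phys. Fluids A 3 (1991).
12. E. Lorenz, *On the existence of a slow manifold*, J. Atmos. Sci. 43 (1986).
13. E. Lorenz, V. Krishnamurthy, *On the nonexistence of a slow manifold*, J. Atmos. Sci. 44 (1987).
14. R. MacKay, *Slow manifolds*, in Energy Localisation and Transfer, World Scientific, 2004.
15. A. Majda, A. Bertozzi, *Vorticity and Incompressible Flow*, Cambridge University Press, 2002.
16. A. Neishtadt, *The separation of motions in systems with rapidly rotating phase*, J. Appl. Math. Mech. 48 (1984).
17. A. Shnirelman, *On the analyticity of particle trajectories in the ideal incompressible fluid*, arXiv:1205.5837.
18. R. Temam, D. Wirosoetisno, *Exponential approximations for the primitive equations of the ocean*, Discrete Contin. Dyn. Syst. B 7 (2007).
19. R. Temam, D. Wirosoetisno, *Stability of the slow manifold in the primitive equations*, SIAM J. Math. Anal. 42 (2010).
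20. J. Vanneste, *Exponential smallness of inertia-gravity-wave generation at small Rossby number*, J. Atmos. Sci. 65 (2008).
21. J. Vanneste, I. Yavneh, *Exponentially small inertia–gravity waves and the breakdown of quasigeostrophic balance*, J. Atmos. Sci. 61 (2004).
22. T. Warn, O. Bokhove, T. Shepherd, G. Vallis, *Rossby number expansions, slaving principles, and balance dynamics*, Q. J. R. Meteorol. Soc. 121 (1995).
23. D. Wirosoetisno, *Exponentially accurate balance dynamics*, Adv. Differential Equations 9 (2004).
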